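\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Emp}[thm]{}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Qlb}{\bar{\mathbb{Q}}_\ell}
\newcommand{\Gm}{\Gamma}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\red}{\operatorname{red}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Ind}{\operatorname{Ind}}

\begin{document}
\title[The Langlands conjecture for definite $F_4$]
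{Galois Representations for Automorphic Forms on the Definite Group of Type $F_4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be the group of type $F_4$ over $\Q$ whose real points are compact. To every automorphic representation of $G$ we attach an $F_4$-valued $\ell$-adic Galois representation which matches its Satake parameters at almost all primes. No form of $G$ has a Shimura variety. We transfer to $E_7$, and return by means of a Tannakian criterion which requires no irreducibility. The same criterion shows that for the definite group of type $E_8$ the weak Langlands conjecture implies the strong one.
\end{abstract}
\maketitle

\section*{Introduction}
Let $\pi$ be an automorphic representation of a reductive group $G$ over a global field, algebraic in the number field case. The weak Langlands conjecture predicts an $\ell$-adic Galois representation for each representation of the dual group $\hat G$. The strong conjecture predicts that they all come from one homomorphism to $\hat G(\Qlb)$. Kazhdan, Larsen and Varshavsky \cite{KLV} deduced the strong conjecture from the weak one when irreducible representations of $\hat G$ give irreducible Galois representations. Over function fields the strong conjecture for cusp forms has since been proved by V.~Lafforgue \cite{La}.

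Over $\Q$ the basic case is that of a group with compact real points, where the conjecture was formulated by Gross \cite{Gr} (see also \cite{BG}). Much is known for classical groups and their similitude groups (see for example \cite{KrS}), and forms on $G_2$ can be studied through $\mathrm{PGSp}_6$ \cite{GS}. These constructions all end on Shimura varieties of abelian type. For $F_4$ there is a conjectural description of the forms of level one and of their Galois representations, and a theta correspondence with $\PGL_2$ \cite{Sh}. We know of no earlier construction which applies to a general form.

The main result of this paper is the strong conjecture, at almost all primes, for every automorphic representation of the definite group of type $F_4$.

We transfer forms from $F_4$ to an outer form of $E_6$, then to $E_7$, and use the Shimura variety of type $E_7$. This produces a Galois representation of dimension $27=26+1$, which is not enough: the group $\mathrm{PSp}_8$ has a representation with the same weights and does not embed in $F_4$. The outer twist removes this obstruction. It shows that the adjoint character of $F_4$ is a true character of the Galois group. As in \cite{KLV}, positivity of characters then determines the root datum. In place of the irreducibility hypothesis of \cite{KLV}, we work at a generic point of an $\ell$-adic family.

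Several ideas are borrowed. Lemma~\ref{conn} uses Serre's argument on components of monodromy groups (see \cite{LP}). Lemma~\ref{dense} follows \cite{EP,FS}. Our proof of the congruence relation follows the strategy of \cite{FC,We}, and rests on the recent preprints \cite{BST,MY}; stronger results on points of exceptional Shimura varieties, due to Lee and Madapusi, are announced in \cite{MY}. Stabilizing functions come from \cite{Lab}, the separation of summands by a character from \cite{HLTT}, and patching over quadratic fields from Blasius and Ramakrishnan.

\section{Main results}
\begin{Emp}
(a) Fix a prime $\ell$ and an isomorphism $\mathbb{C}\cong\Qlb$. For a finite set of primes $S$, let $\Gm_S$ be the Galois group of the maximal extension of $\Q$ unramified outside $S\cup\{\infty\}$. Frobenius elements $\Frob_p$ are geometric.

(b) A connected reductive group $G$ over $\Q$ is \emph{definite} if $G(\R)$ is compact. If $\pi$ is an automorphic representation unramified at $p$, its Satake parameter is denoted by $c_p(\pi)$. We write $g\sim c$ if the semisimple part of $g$ is conjugate to $c$.

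(c) Let $G_4$ be the definite group of type $F_4$. It is split at every prime. Its dual group is denoted by $F_4$. Let $r_{52}$ be the adjoint representation of $F_4$, and $r_{27}$ the sum of the $26$-dimensional and the trivial one.
\end{Emp}

\begin{thm}\label{main}
There is a finite set of primes $S_0$ with the following property. Let $S\supset S_0\cup\{\ell\}$ be finite, and let $\pi$ be an automorphic representation of $G_4$ which is unramified outside $S$. Then there exists a continuous homomorphism
$$\rho_\pi\colon\Gm_S\to F_4(\Qlb)$$
such that $\rho_\pi(\Frob_p)\sim c_p(\pi)$ for all $p\notin S$.
\end{thm}

\begin{Emp}
{\bf Remarks.} (a) There is no hypothesis on the weight, on the ramified components of $\pi$, or on $\ell$. The proof also applies to non-classical points of the completed Hecke algebra.

(b) The set $S_0$ does not depend on $\pi$ or $\ell$, but it is not explicit. We prove nothing about $\rho_\pi$ at the primes of $S$.
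\end{Emp}

For $E_8$ we have no source of Galois representations, and the result is conditional.

\begin{thm}\label{e8}
Let $G$ be the definite group of type $E_8$, and let $S\ni\ell$ be finite. Suppose that for every automorphic $\pi$ unramified outside $S$ there is a continuous representation $\Gm_S\to\GL_{248}(\Qlb)$ with $\Frob_p\sim\Ad c_p(\pi)$ for all $p\notin S$. Then for every such $\pi$ there is a continuous homomorphism $\Gm_S\to\hat G(\Qlb)$ with $\Frob_p\sim c_p(\pi)$ for all $p\notin S$.
\end{thm}

\section{A Tannakian criterion}
Let $K\supset\bar\Q$ be an algebraically closed field, $R\subset K$ a subring with a compact Hausdorff ring topology, and $\Delta$ a profinite group. A point of a torus over $\bar\Q$ with values in $K$ is \emph{generic} if it lies in no proper closed subset defined over $\bar\Q$.

\begin{Emp}\label{cont}
(a) Call a representation of $\Delta$ over $K$ \emph{continuous} if its matrix coefficients are $K$-linear combinations of continuous functions $\Delta\to R$. This class is stable under sums, tensor products, duals and subquotients, and under restriction and induction for open subgroups. It contains every semisimple representation whose trace is a continuous $R$-valued function, because the matrix coefficients are then combinations of translates of the trace.

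(b) Such a combination can be written as $\sum k_if_i$ with the $k_i$ linearly independent over $R$, so its zero set is closed. Hence Zariski closed sets have closed preimages in $\Delta$.

(c) Suppose that the trace of a continuous representation lies in $R$ on a dense subset. By (b) it equals $f/d$, where $d\in R$ and $f$ is continuous with values in the compact set $dR$. So the trace is a continuous $R$-valued function.

The Zariski closure of the image of a representation is called its \emph{monodromy group}.
\end{Emp}

\begin{lemma}\label{conn}
Let $T$ be a torus over $\bar\Q$, embedded by $r$ in a product $\GL$ of general linear groups. Let $\rho\colon\Delta\to\GL(K)$ be continuous and semisimple. Suppose that for $\gamma$ in a dense subset we have $\rho(\gamma)\sim r(c_\gamma)$ with $c_\gamma\in T(K)$. Suppose also that, as $\gamma$ varies in any non-empty open set, the $c_\gamma$ lie in no proper closed subset defined over $\bar\Q$. Then the monodromy group $H$ of $\rho$ is connected, and a conjugate of $r(T)$ is a maximal torus of $H$.
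\end{lemma}
\begin{proof}
Let $Z$ be the closed set of characteristic polynomials of elements of $r(T)$. By \ref{cont} (b), those of $H$ lie in $Z$, and each component $C$ of $H$ has open preimage in $\Delta$. Every semisimple element of $C$ is conjugate into a fixed coset $nT'$, where $T'$ is a torus and $n$ is an element of finite order commuting with it. So the characteristic polynomials of $C$ form a closed set defined over $\bar\Q$, which by hypothesis is all of $Z$. In particular $C$ contains a unipotent element, and $C=H^\circ$.

Diagonalize $r(T)$ and a maximal torus of $H$. The latter lies in the union of the translates of $r(T)$ by permutations and has the same dimension, so it is one of them.
\end{proof}

Now let $(\hat G,r)$ be $F_4$ or $E_8$ with its adjoint representation, or the simply connected $E_7$ with its representation of dimension $56$. Let $T$ be a maximal torus, $\Phi$ the root system and $W$ the Weyl group. In each case $W$ is the full group of linear automorphisms of the set of weights of $r$. This is also true for $r_{27}$.

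\begin{lemma}\label{embed}
Let $H$ be a connected reductive group with maximal torus $T$. If $r|_T$ extends to a representation of $H$, then the identity of $T$ extends to an embedding $H\to\hat G$.
\end{lemma}
\begin{proof}
The Weyl group of $H$ preserves the weights of $r$, so it lies in $W$. Thus each root $\beta$ of $H$ has the form $c\alpha$ with $\alpha\in\Phi$ and $c>0$, and $\beta^\vee=\alpha^\vee/c$. For $E_7$, take a weight $\omega$ with $\langle\omega,\alpha^\vee\rangle=1$. Then $\omega-c\alpha$ is a weight, so $c=1$. In the other cases $\alpha-c\alpha$ is a weight, so $c$ is $1$ or $2$, and $c=2$ is impossible since $\alpha^\vee/2$ is not a cocharacter.

It remains to see that the roots of $H$ form a closed subsystem, since the corresponding subgroup of $\hat G$ then has the root datum of $H$. Closedness can fail only for $F_4$, and for two orthogonal short roots of $H$ whose sum is not a root of $H$. We may take them to be $e_3,e_4$. They generate a subgroup of $H$ of type $A_1\times A_1$. The weights of $r_{52}$ in $e_1+\Z e_3+\Z e_4$ are $e_1$, $e_1\pm e_3$ and $e_1\pm e_4$, each of multiplicity one, and they must form a representation of this subgroup. But $e_1+e_3$ and $e_1+e_4$ are both highest weights, so $e_1$ occurs at least twice. This is a contradiction.
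\end{proof}

\begin{lemma}\label{class}
There is a proper closed subset $Y\subset T$, defined over $\Q$, with the following property. Let $t\in T$ and $c\in T\setminus Y$. If $r(t)\sim r(c)$, or if $r_{27}(t)\sim r_{27}(c)$, then $t\in Wc$. For $E_7$ it suffices that every eigenvalue of $r(t)$ be an eigenvalue of $r(c)$.
\end{lemma}
\begin{proof}
Choose a map $j$ from the list of weights to itself with $\omega(t)=j(\omega)(c)$, bijective in the first case. If $j$ is not linear, it violates an integral relation among the weights, and this puts $c$ in a proper closed subset. Let $Y$ be the union of these finitely many subsets. A linear bijection $j$ lies in $W$.

For $E_7$ the $56$ weights have equal length. The $28$ tensors $\omega\otimes\omega$ have Gram matrix with diagonal entries $9/4$ and other entries $1/4$, so they span the symmetric square, which has dimension $28$. Hence a linear $j$ is an isometry, and so is bijective.
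\end{proof}

Together the three lemmas give the criterion.

\begin{prop}\label{crit}
Let $\rho$ be a continuous semisimple representation of $\Delta$. Suppose that for $\gamma$ in a dense subset $\rho(\gamma)\sim r(c_\gamma)$, with $c_\gamma\in T(K)$ generic. Then $\rho\cong r\circ\rho'$, where $\rho'\colon\Delta\to\hat G(K)$ satisfies $\rho'(\gamma)\sim c_\gamma$ for these $\gamma$.\qed
\end{prop}

\begin{lemma}\label{spec}
Let $\rho\colon\Delta\to\hat G(K)$ be a homomorphism whose trace in some faithful representation is a continuous $R$-valued function. Let $x$ be a $\bar\Q$-algebra homomorphism from the integral closure of $R\otimes\Q$ in $K$ to $\Qlb$, continuous on $R$. Then there is a continuous $\rho_x\colon\Delta\to\hat G(\Qlb)$ with $f(\rho_x(\gamma))=x(f(\rho(\gamma)))$ for all $\gamma$ and all $f\in\bar\Q[\hat G]^{\hat G}$.
\end{lemma}
\begin{proof}
The conjugation invariant functions on $\hat G^n$ are integral over the algebra generated by traces of words in the faithful representation \cite{Vi}. So we may apply $x$ to their values on $\rho(\Delta)^n$. The result is a $\hat G$-pseudocharacter. It comes from a homomorphism $\rho_x$ with reductive monodromy group (\cite[Prop.~11.7]{La}, \cite[Thm~4.5]{BHKT}). In the faithful representation $\rho_x$ is semisimple with continuous trace, hence continuous.
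\end{proof}

\section{Families of automorphic forms}
This section shows that Satake parameters are generic in $\ell$-adic families, and proves Theorem~\ref{e8}.

\begin{Emp}
Let $G$ be definite, and let $K^\ell\subset G(\A_f^\ell)$ be a compact open subgroup, hyperspecial outside a finite set $S\ni\ell$. Let $\cO\subset\Qlb$ be the ring of integers of a large finite extension of $\Q_\ell$, with maximal ideal $\mathfrak m$. A small uniform pro-$\ell$ open subgroup $U\subset G(\Q_\ell)$ acts freely on $G(\Q)\backslash G(\A_f)/K^\ell$, with finitely many orbits, say $h$. Let $C$ be the module of continuous $\cO$-valued functions on this space.

The continuous $U$-endomorphisms of $C$ form a compact ring $M_h(\Lambda)$, where $\Lambda=\cO[[U]]$ is a noetherian domain. Let $\T$ be the closed subring generated by the spherical Hecke algebras $\mathcal H_p$, $p\notin S$. A \emph{point} of $\T$ is a continuous $\cO$-algebra homomorphism to $\Qlb$. Every automorphic $\pi$ with $\pi^{K^\ell}\ne0$ defines one, since it occurs in $(C\otimes V)^{U'}$ for an algebraic representation $V$ and an open $U'\subset U$. A set of points is \emph{separating} if no non-zero element of $\T$ vanishes on it.
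\end{Emp}

\begin{lemma}\label{dense}
Let $U_n$ be open subgroups of $U$ shrinking to $1$, with smooth characters $\psi_n$. Fix an irreducible representation of $G(\R)$ and an integer $n_0$. The $\pi$ with this archimedean component, for which $\pi^{K^\ell}$ contains $\psi_n$ for some $n\ge n_0$, form a separating set.
\end{lemma}
\begin{proof}
Let $t\ne0$, and scale it so that it is a non-zero endomorphism of $C/\mathfrak m$. It is non-zero on $(C/\mathfrak m)^{U_n}$ for large $n$. Extend $\cO$ so that $\psi_n$ and a $U$-stable lattice $V^\circ\subset V$ are defined over it. Then $\psi_n\equiv1$ modulo $\mathfrak m$, and for large $n$ the group $U_n$ acts trivially on $V^\circ/\mathfrak m$. As $U_n$ acts freely, $(C\otimes V^\circ\otimes\psi_n^{-1})^{U_n}$ maps onto $(C/\mathfrak m)^{U_n}\otimes V^\circ/\mathfrak m$. So $t$ is non-zero on the former module. This is a lattice in a space of automorphic forms of the required kind, on which $\T$ acts semisimply.
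\end{proof}

In particular $\T$ is reduced. It embeds in $M_h(D)$, where $D$ is the skew field of fractions of $\Lambda$, so it has at most $h$ non-zero elements with pairwise products zero. Hence it has finitely many minimal primes. Each of them is an annihilator, and so is closed.

\begin{lemma}\label{generic}
Let $G$ be adjoint and $p\notin S$. Then every non-zero $\Z$-valued $f\in\mathcal H_p$ is a non-zero-divisor in $\T$.
\end{lemma}
\begin{proof}
Put $U_n=U^{\ell^n}$. For a fixed $f'\in\mathcal H_p$ and large $n$, only the identity contributes to the trace formula for $f'$ on $C^{U_n}$. Thus the Satake parameters occurring in $C^{U_n}$ become equidistributed for the Plancherel measure. The zero set of $f$ has measure zero, so the kernel of $f$ on $C^{U_n}$ has rank $o([U:U_n])$. By Harris's theorem on the growth of coinvariants \cite[Thm~2.1]{BLLS}, the cokernel of $f$ on $\Lambda^h$ has rank zero. So $f$ is invertible in $M_h(D)$.
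\end{proof}

\begin{lemma}\label{interp}
Let $\Delta$ be $\Gm_\Sigma$, or a double cover of it, for a finite set $\Sigma\supset S$. For each $\gamma\in\Delta$ lying over a Frobenius element, let $Q_\gamma\in\T[X]$ be monic of degree $d$. Let $\cX$ be a separating set. Suppose that each $x\in\cX$ has a continuous $\rho_x\colon\Delta\to\GL_d(\Qlb)$ such that $\rho_x(\gamma)$ has characteristic polynomial $x(Q_\gamma)$ for the $\gamma$ over a set of primes of density one.

Then there is a continuous map $Q\colon\Delta\to\T[X]$ which specializes to the characteristic polynomial of $\rho_x$ at each $x\in\cX$. Its image under any homomorphism from $\T$ to an algebraically closed field of characteristic zero is the characteristic polynomial of a semisimple representation.
\end{lemma}
\begin{proof}
The ring $\T$ is a compact subring of $\prod_{x\in\cX}x(\T)$. By the Chebotarev theorem, for each finite subset of $\cX$ and each $\gamma\in\Delta$, the coefficients of the characteristic polynomials of the $\rho_x(\gamma)$ lie in the image of $\T$. By compactness they come from $\T$. The trace is then a pseudocharacter, and we apply \cite[Thm~1]{Ta}.
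\end{proof}

If the hypothesis holds at all primes outside $\Sigma$, then $Q(\gamma)=Q_\gamma$, and the conclusion gives a representation with these Frobenius polynomials at \emph{every} point of $\T$.

\begin{Emp}\label{genpt}
{\bf The generic point.} Let $G$ be adjoint and split outside $S$, and let $x$ be a point of $\T$. Choose a minimal prime contained in $\ker x$. Let $R$ be the quotient of $\T$ by it, and $K$ an algebraic closure of the fraction field of $R$. Extend $x$ to the integral closure of $R[1/\ell]$ in $K$. This identifies $\Qlb$ with a subfield of $K$, and enlarging $\cO$ replaces $R$ by $R\cO$. The map $\mathcal H_p\to K$ defines a Satake parameter $c_p\in T(K)$, which specializes to that of $x$. By Lemma~\ref{generic}, $c_p$ is generic for every $p\notin S$.
\end{Emp}

\begin{proof}[Proof of Theorem~\ref{e8}]
Let $x$ be the point defined by $\pi$. Lemma~\ref{interp} gives a continuous semisimple representation over $K$ with $\Frob_p\sim\Ad c_p$. Apply Proposition~\ref{crit} and Lemma~\ref{spec}.
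\end{proof}

\section{The congruence relation for $E_7$}
In this section $G$ is the adjoint group of type $E_7$ over $\Q$ which is split at all primes and has real form $E_{7(-25)}$. Its Shimura varieties $\Sh_K$ have dimension $27$ and are defined over $\Q$. We consider levels $K$ inside a fixed neat $K_0$. Let $\Omega$ be the set of the $56$ minuscule weights of $\hat G$, and $V$ the $\ell$-adic local system attached to an algebraic representation.

\begin{prop}\label{ES}
There is a finite set $S_0$, independent of $K$, $V$ and $\ell$, with the following property. If $p\notin S_0\cup\{\ell\}$ and $K=K_pK^p$ with $K_p$ hyperspecial, then $H^*_c(\Sh_{K,\bar\Q},V)$ is unramified at $p$, and $\Frob_p$ is annihilated on it by
$$P(X)=\prod_{\omega\in\Omega}(X-p^{27/2}e^\omega)\in\mathcal H_p[X].$$
\end{prop}

\begin{Emp}\label{inputs}
{\bf Integral models.} For $p$ outside a finite set $S_0$, the variety $\Sh_K$ has a smooth model $\cS$ over $\Z_{(p)}$ with ample canonical bundle. The transition maps as $K^p$ varies are finite \'etale, and for $K=K_0$ there is a relative normal crossings compactification \cite{BST,MY}. Let $\Sh_\infty\to\Sh_K$ be the $G(\Z_p)$-torsor of infinite level at $p$. Let $\nu$ be a minuscule cocharacter of $G$ over $\Z_p$. Let $M$ be its centralizer, and $N$ the unipotent group on whose Lie algebra it has weight $1$. We use the following results of \cite{MY}; they are stated in its introduction, except for the reduction to $MN$, which is in its \S3.6.

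(i) A point of $\Sh_K$ over a complete discretely valued field with perfect residue field of characteristic $p$ extends to $\cS$ if and only if its $G(\Z_p)$-valued Galois representation is potentially crystalline.

(ii) The torsor $\Sh_\infty$ is the \'etale realization of an aperture (a group-theoretic analogue of a $p$-divisible group) on the completion of $\cS$. The map to the stack of apertures is formally \'etale, and the maps to the stacks of truncated apertures are smooth. In particular the special fibre carries a $G$-crystal of type $\nu$. It has Ekedahl--Oort strata and Newton strata $\cS_b$, and the ordinary stratum is open and dense. The rational Galois representation of a point determines the Newton stratum of its reduction.

(iii) Over the residue disc of an ordinary point of $\cS(\bar{\mathbb F}_p)$ the torsor reduces to $MN(\Z_p)$, and the induced $M(\Z_p)$-torsor is given by $\nu\circ\cyc$. The disc contains a special point, the canonical lift, at which the inertia representation is $\nu\circ\cyc$.
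\end{Emp}

Let $\mathcal Z\subset\cS\times\cS$ be the closure of a Hecke correspondence at $p$. Points related by the correspondence have isomorphic rational Galois representations. So by (i) both projections of $\mathcal Z$ are proper, and by (ii) its special fibre lies in $\bigcup_b\cS_b\times\cS_b$.

\begin{lemma}\label{dom}
The first projection of $\mathcal Z$ is finite over the ordinary stratum, and every component of the special fibre of $\mathcal Z$ dominates a component of this stratum.
\end{lemma}
\begin{proof}
Let $X_b$ be the affine Deligne--Lusztig variety attached to $b$ and $\nu$, let $\nu_b$ be the Newton point, and let $J_b$ be the automorphism group of the isocrystal. Take $\nu$ dominant. Then
$$\dim X_b=\langle\rho,\nu-\nu_b\rangle-\tfrac12\operatorname{def}(b),\qquad
\dim\cS_b\le\dim X_b+\langle2\rho,\nu_b\rangle.$$
The first formula is \cite[Thm~3.1]{Zh}. The second is the dimension formula for Newton strata in $G(\breve\Z_p)\nu(p)G(\breve\Z_p)$ \cite[Thm~2.23]{He}, transported to $\cS$ by the smoothness in (ii).

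We claim that a complete subvariety $Y\subset\cS_b$ has dimension at most $\dim X_b$. On the perfection of the normalization of $Y$, the isocrystal is given by a pro-\'etale $J_b(\Q_p)$-torsor \cite[Thm~I.2.1]{FaS}. Its monodromy is compact, by normality. On the corresponding profinite cover the crystal defines a map to $X_b$. The image is bounded, hence fixed pointwise by an open subgroup of $J_b(\Q_p)$, so the map descends to a finite cover of $Y$. Each fibre is complete and maps to one Ekedahl--Oort stratum. By the Kodaira--Spencer isomorphism the canonical bundle of $\cS$ comes from the stack of zips, so it is torsion on such a stratum (cf.\ \cite[\S3.2]{GK}). It is also ample. Hence the fibres are finite, which proves the claim.

A component of the special fibre of $\mathcal Z$ has dimension $27$. If its generic point lies over $\cS_b$, we obtain
$$27\le\dim\cS_b+\dim X_b\le27-\operatorname{def}(b).$$
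So $b$ has defect zero. As $G$ is split at $p$ and $\nu$ is minuscule, $b$ is ordinary. Then $\dim X_b=0$, and both assertions follow.
\end{proof}

Let $w$ be a point of $\Sh_\infty$ lying over a point with values in a finite extension of $\breve\Q_p$. Call $w$ \emph{adapted} if it has ordinary reduction $\red(w)\in\cS(\bar{\mathbb F}_p)$, and an open subgroup of inertia acts on it through $MN(\Q_p)$ with $M$-component $\nu\circ\cyc$. By (i) and (ii), the set of adapted points is stable under $MN(\Q_p)$. By (iii), the adapted points above a given point with ordinary reduction form one $MN(\Z_p)$-orbit. Put $a=\nu(p)^{-1}$, and let $F$ be the Frobenius morphism of the special fibre.

\begin{lemma}\label{ord}
If $w$ is adapted, then $\red(wa)=F\red(w)$, and $\red(wn)=\red(w)$ for all $n\in N(\Q_p)$.
\end{lemma}
\begin{proof}
We have $a^{-1}MN(\Z_p)a\subset G(\Z_p)$. So $w\mapsto wa$ defines a section of a Hecke correspondence over each ordinary residue disc. The disc is connected and $\mathcal Z$ is finite over it, so $\red(wa)$ depends only on the disc. We may therefore assume that $w$ lies over the canonical lift, with inertia action $\nu\circ\cyc$.

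The Galois action on this special point is given by the reflex norm of its cocharacter. Comparing the two descriptions on inertia, we see that this cocharacter is defined over $\Q_p$, and that the Artin symbol of $z\in\Q_p^\times$ sends $w$ to $w\nu(z)$. For $z=p^{-1}$ the symbol is an arithmetic Frobenius. This proves the first formula.

For large $i$ we have $a^{-i}na^i\in N(\Z_p)$. Then $F^i\red(wn)=\red(wna^i)=\red(wa^i)=F^i\red(w)$, and $F$ is injective on points.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{ES}]
Push $V$ forward to level $K_0$, where it is tame along the boundary. It follows that the cohomology is unramified and equal to that of the special fibre. There $f\in\mathcal H_p$ acts through the specialization of its cycle, and $P(F)$ acts through a cycle whose components are as in Lemma~\ref{dom}. To show that this cycle is zero, it suffices to evaluate it at a general ordinary point $\red(w)$.

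By the Iwasawa decomposition and Lemma~\ref{ord}, the correspondence $F^if$ sends this point to
$$\sum_{m\in M(\Q_p)/M(\Z_p)}\Big(\int_{N(\Q_p)}f(mn)\,dn\Big)\red(wma^i).$$
Thus the action factors through the spherical Hecke algebra of $M$. Normalize the Satake isomorphism of $M$ so that the constant term above has the same transform as $f$. Then $F$ corresponds to $\delta_{MN}^{1/2}(a)e^{-\nu}=p^{27/2}e^{-\nu}$, which is a root of $P$.

So the cycle vanishes at every level $K^p$. Taking levels at which a lattice in $V$ becomes constant modulo $\ell^n$, we see that the cohomological correspondence on $V$ vanishes as well.
\end{proof}

\section{Transfer from $F_4\times U(1)$ to $E_7$}
We use the existence of transfer and the fundamental lemma, in the standard, twisted and non-standard cases \cite{Ng,W1,W2,LMW}. We enlarge $S_0$ so that it contains $2$ and the small primes excluded in these papers. Orbital integrals are normalized by the square root of the discriminant. Transfers are taken up to non-zero constants.

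\begin{Emp}\label{TF}
{\bf The trace formula.} (a) Let $G$ be semisimple or definite; in the definite case we allow a twist by an involution. Let $f=\otimes f_v$ be a test function which at some prime is supported on strongly regular semisimple elements. If $G$ is not definite, assume that $f_\ell$ is cuspidal, and that $f_\infty$ is a pseudo-coefficient of a discrete series representation with regular highest weight. Then the trace of $f$ on the discrete spectrum equals the strongly regular elliptic term \cite[\S7]{Ar}. Hence, by \cite[Thm~6.4.C]{KS},
$$\Tr f=\sum_H\iota(G,H)\,ST^H_e(f^H),$$
where $H$ runs over the elliptic endoscopic data and $\iota(G,H)\neq0$. No weighted orbital integrals occur. Every unitary representation with the infinitesimal character of such an $f_\infty$ is in the discrete series \cite{SR}.

(b) Call $f_\ell$ \emph{stabilizing} if its regular orbital integrals vanish off the elliptic set and are constant on stable classes. Then only the principal datum contributes, because the other data define non-trivial characters on the set of conjugacy classes in an elliptic stable class.

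(c) Let $v$ be a prime at which $G$ is quasi-split, with minimal Levi subgroup $T$. Let $T_0\subset T(\Q_v)$ be compact open, and let $a$ be a strictly dominant element of the split part of $T$. For $j\ge1$, a \emph{Casselman function} is one whose orbital integrals are $1$ on $a^jT_0$ and vanish off its conjugates. Its trace on $\pi$ is a fixed non-zero multiple of $\sum\xi(a)^j$, summed over the exponents $\xi$ of the Jacquet module which are trivial on $T_0$ \cite{Ca}. If $T$ is split, it can be taken with strongly regular support.

(d) We shall compare two traces while the components outside a finite set vary over the spherical Hecke algebra. Both sides are finite combinations of characters of this algebra, so each character can be treated separately. On one side, the coefficient of the character of interest will be, up to a non-zero factor, a non-empty sum $\sum m_iz_i^j$ with $m_i>0$ and $z_i\neq0$. This is non-zero for some $j\ge1$, so the character occurs on the other side.
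\end{Emp}

\begin{Emp}\label{types}
{\bf Types.} (a) Let $\mathfrak g$ be the Lie algebra of $G$ over $\Q_v$, with an invariant form and an additive character $\psi_0$. For $\varphi\in C_c^\infty(\mathfrak g)$ and large $n$, define a function $\varphi_n$ on $G(\Q_v)$, supported near $1$, by $\varphi_n(\exp Y)=\hat\varphi(v^{-2n}Y)$. Transfer on Lie algebras commutes with the Fourier transform, in the standard case \cite{W1} and in the non-standard case \cite[\S1.8]{W2}. Transfer factors are invariant under scaling by squares, and near $1$ those of the group and of the Lie algebra agree. So in standard endoscopy, if $\varphi$ transfers to $\varphi'$, then $\varphi_n$ transfers to $\varphi'_n$ for large $n$.

(b) Let $v=\ell$. A \emph{type} is a pair $(X,L)$, where $L\subset\mathfrak g$ is a lattice and $X+L^\perp$ consists of regular elliptic elements. For large $n$, the map $\exp Y\mapsto\psi_0(\ell^{-2n}\langle X,Y\rangle)$ is a character of the group $\exp(\ell^{2n}L)$. We denote it by $(X,L)_n$. If $\varphi$ is the characteristic function of $X+L^\perp$, then $\varphi_n$ is a positive multiple of the projector onto this character.

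(c) Call $\varphi$ \emph{elliptic} if it is supported on regular elliptic elements. It is then a linear combination of such characteristic functions. So for large $n$, a representation $\pi$ with $\Tr\pi(\varphi_n)\ne0$ contains $(X,L)_n$ for one of finitely many types depending only on $\varphi$. If $\varphi\ge0$, then $\Tr\pi(\varphi_n)\ge0$. This trace is positive if $\pi$ contains $(X,L)_n$ and $\varphi>0$ on $X+L^\perp$.

(d) Call an elliptic $\varphi$ \emph{stable} if its orbital integrals are constant on stable classes. By (a), $\varphi_n$ is then stabilizing. Every test function $b$ on the set of regular elliptic stable classes is the stable orbital integral of a stable $\varphi$. If $b\ge0$, we can take $\varphi\ge0$, and positive on a given compact set on which $b>0$.
\end{Emp}

\begin{lemma}\label{inner}
Let $G$ and $G'$ be inner forms of a semisimple group of type $E_7$, isomorphic at all primes other than $\ell$. Fix a type $(X,L)$ for $G$, and let $n$ be large. Let $\pi$ be a discrete automorphic representation of $G$ with trivial central character, unramified outside $\Sigma\ni\ell$, such that $\pi_\ell$ contains $(X,L)_n$ and $\pi_\infty$ is a discrete series representation with regular highest weight.

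Let $w\notin\Sigma$ be a prime, and let $\pi'_\infty$ be any discrete series representation of $G'(\R)$ with the infinitesimal character of $\pi_\infty$. Then $\pi'_\infty$ is the component of a discrete automorphic $\pi'$ with trivial central character, such that $\pi'_p\cong\pi_p$ for $p\notin\Sigma\cup\{w\}$.
\end{lemma}
\begin{proof}
At $\ell$ use $\varphi_n$ and $\varphi'_n$, where $\varphi\ge0$ is stable and positive on $X+L^\perp$, and $\varphi'$ is stable with the same stable orbital integrals. At $\infty$ use pseudo-coefficients of $\pi_\infty$ and $\pi'_\infty$; their stable orbital integrals are proportional. On both groups use a Casselman function at $w$, and the characteristic function of a small compact open subgroup at the other primes of $\Sigma$. Average all these functions over the centre. By \ref{TF} (a) and (b) the two traces are proportional, and \ref{TF} (d) applies.
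\end{proof}

\begin{Emp}\label{E}
Fix $S\supset S_0\cup\{\ell\}$. An \emph{admissible field} is a field $E=\Q(\sqrt{-q})$, with $q\notin S$ a prime congruent to $3$ modulo $4$, in which $\ell$ is inert and the other primes of $S$ split. Every $p\notin S$ splits in infinitely many admissible fields. Let $\eta$ be the quadratic character of $E$, and $U(1)$ its norm one torus.

The group $G_4$ is the automorphism group of a definite Albert algebra. It is the fixed group of an involution $\theta$ of the adjoint group of type $E_6$ attached to the cubic norm. Twisting this group by $E$ through $\theta$, we get a definite adjoint group $G_6$, quasi-split at all primes, with $G_6^\theta=G_4$. The principal endoscopic group of $(G_6,\theta)$ is the split form of $G_4$, with the $L$-embedding given by $F_4=\hat G_6^\theta$. Its transfer factors are constant. Fix an irreducible representation $V$ of $G_4(\R)$ with regular highest weight.
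\end{Emp}

\begin{lemma}\label{twisted}
There are a type $(X_0,L_0)$ for $G_4$ and finitely many types $(X_i,L)$ for $G_6$ such that the following holds for large $n$. Let $\pi$ be an automorphic representation of $G_4$, unramified outside $S$, such that $\pi_\infty=V$ and $\pi_\ell$ contains $(X_0,L_0)_n$. Then there is an automorphic representation $\Pi$ of $G_6$ such that:

(a) $c_p(\Pi)=c_p(\pi)\rtimes\Frob_p$ for $p\notin S\cup\{q\}$;

(b) the infinitesimal character of $\Pi_\infty$ is the image of that of $V$;

(c) $\Pi_\ell$ contains some $(X_i,L)_n$;

(d) the Jacquet module of $\Pi_q$ for a Borel subgroup is non-zero.
\end{lemma}
\begin{proof}
We choose functions $f_v$ on $G_4$ and $\tilde f_v$ on $G_6\theta$ with the same transfer to the principal endoscopic group. Near $\theta$, descent identifies stable twisted orbital integrals with stable orbital integrals on $\operatorname{Lie}G_6^\theta$. Here conjugacy classes within a stable class correspond bijectively, since $H^1(\Q_p,G_4)$ is trivial. The norm map then becomes the non-standard correspondence of type $(F_4,F_4)$ (see \cite[Ch.~3]{W2}).

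\emph{The prime $\ell$.} Take $X_0$ regular in an unramified Coxeter torus, and $L_0^\perp$ small. Let $\varphi\ge0$ be stable, positive on $X_0+L_0^\perp$, and supported on elements whose centralizer is such a torus. Put $f_\ell=\varphi_n$. Let $\varphi'$ be a stable function on $\operatorname{Lie}G_6^\theta$ matching $\varphi$ in the non-standard sense, with support of the same kind.

The support of $\varphi'$ is regular and elliptic in $\operatorname{Lie}G_6$. Indeed, the roots of $E_6$ restrict to roots of $F_4$. Moreover a Coxeter element of $W(E_6)^\theta$ is a Coxeter element of $W(E_6)$, so it has eigenvalues of order $3$ on the plane where $\theta=-1$. We can therefore write $\varphi'=\sum c_i1_{X_i+(L^+)^\perp}$, where $L=L^+\oplus L^-$ is a sum of lattices in the eigenspaces of $\theta$ and the $(X_i,L)$ are types for $G_6$.

Let $\tilde f_\ell$ be the translate by $\theta$ of the corresponding combination of projectors onto the $(X_i,L)_n$. The map $(Y^-,Y^+)\mapsto\exp(-Y^-)\,\theta\exp(Y^+)\exp(Y^-)$ identifies $\frac12\ell^{2n}L^-\times\ell^{2n}L^+$ with $\theta\exp(\ell^{2n}L)$, and in these coordinates $\tilde f_\ell$ is a multiple of $\varphi'_n(\exp Y^+)$. So the descent of $\tilde f_\ell$ is $\varphi'_n$. By \ref{types}, $\tilde f_\ell$ is stabilizing and matches $f_\ell$.

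\emph{The other primes of $S$.} Let $f_p$ be the characteristic function of a small compact open subgroup. Non-standard transfer and descent provide $\tilde f_p$.

\emph{The prime $q$.} Let $f_q$ be a Casselman function for which $a^jT_0$ consists of squares. These are norms of strongly regular elements $t\theta$, with $t$ in the maximally split torus of $G_6$. So there is a matching $\tilde f_q$ supported on conjugates of such elements.

\emph{The real place.} Let $f_\infty$ be the character of $V$. By Jantzen's formula \cite{Ja}, it matches the twisted character of the representation described in (b).

By \ref{TF} (a) and (b), the traces of $f$ and $\tilde f$ are proportional. By \ref{TF} (d), some $\Pi$ satisfying (a) has non-zero twisted trace against each $\tilde f_v$. This gives (b) and (c). It gives (d) by the twisted form of Casselman's theorem \cite[\S5.10]{HL}.
\end{proof}

\begin{Emp}
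Let $G_7$ be the split simply connected group of type $E_7$. Its dual group contains $F_4\times\PGL_2$, and under this subgroup
\begin{equation}\label{branch}
\Ad=r_{52}\oplus(r_{27}\otimes\Ad_{\PGL_2}).
\end{equation}
The centralizer $\hat H$ of the diagonal torus of $\PGL_2$ is a Levi subgroup of type $E_6$. It is the connected centralizer of the element $s$ of order two of this torus. The Weyl element of $\PGL_2$ commutes with $s$ and acts on $\hat H^{\rm der}$ as $\theta$. Sending the generator of $\operatorname{Gal}(E/\Q)$ to it defines an elliptic endoscopic datum $H=H_E$ of $G_7$.

The group $H$ has centre $U(1)$, simply connected derived group, and a surjection $\det\colon H\to U(1)$ which is the cube map on the centre. It has a definite inner form $H_c$ with adjoint group $G_6$. The map $H_c\to G_6$ is onto on rational, local and adelic points, since the cokernels are killed by both $2$ and $3$. So for a character $\chi$ of $U(1)(\A)/U(1)(\Q)$ we obtain an automorphic representation $\Pi\otimes\chi$ of $H_c$. For $\Pi$ as in Lemma~\ref{twisted}, its Satake parameters in $\hat G_7$ are $(c_p(\pi),\sigma_\chi(\Frob_p))$. Here $\sigma_\chi$ is the dihedral parameter with $\Ad\sigma_\chi=\eta\oplus\Ind\chi_E$, where $\chi_E(z)=\chi(z/\bar z)$.

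Transfer factors transform under the centre $\mu_2(\A)$ of $G_7(\A)$ by a character $\lambda$, which is trivial on $\mu_2(\Q)$ and at the primes outside $S\cup\{q\}$ \cite[\S5.1]{KS}. Fix a character $\chi_0$, unramified outside $S\cup\{q\}$, which restricts to $\lambda$ and has $\chi_{0,\infty}(z)=z^k$ with $k$ large.

Let $G_7^c$ be the adjoint group of type $E_7$ which is definite and split at all primes other than $\ell$.
\end{Emp}

\begin{prop}\label{transfer}
There are a finite set $\Sigma\supset S\cup\{q\}$ and a type for $G_4\times U(1)$ such that the following holds for large $n$. Let $\pi\otimes\chi$ be an automorphic representation containing the $n$-th character of this type. Assume that $\pi$ is unramified outside $S$ with $\pi_\infty=V$, and that $\chi$ is unramified outside $\ell$ with $\chi_\infty=1$. Then $G_7^c$ has an automorphic representation, unramified outside $\Sigma$, whose Satake parameters have images
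$$(c_p(\pi),\sigma_{\chi_0\chi^2}(\Frob_p))\in\hat G_7.$$
The set $\Sigma\setminus(S\cup\{q\})$ can be chosen to avoid any given finite set.
\end{prop}
\begin{proof}
Take $(X_0,L_0)$ and $\Pi$ from Lemma~\ref{twisted}, and put $\Pi'=\Pi\otimes\chi_0\chi^2$. Choose the type $(Z,L_1)$ on $U(1)$ with $Z$ large. For large $n$, the representation $\Pi'_\ell$ then contains one of finitely many types for $H$, whose cosets consist of $G_7$-regular elements. Let $\mathcal C$ be the union of these cosets. We construct a test function $f$ on $G_7$ for which only $H$ contributes, and for which $f^H$ is as in \ref{TF} (d).

\emph{The prime $\ell$.} Let $b\ge0$ be a test function on the $G_7$-regular elliptic stable classes of $\operatorname{Lie}H$, positive on $\mathcal C$. Normalize transfer factors to be $1$ on a Kostant section \cite{Ko}. Then $\Delta(Y_H,\cdot)$ is a character $\kappa(Y_H)$ of the group of conjugacy classes in a stable class. Choose an elliptic $\varphi$ on $\operatorname{Lie}G_7$ whose orbital integral at $Y$ is $\sum_{Y_H}b(Y_H)\overline{\Delta(Y_H,Y)}$, and put $f_\ell=\varphi_n$.

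By orthogonality, the transfer of $\varphi$ to any datum, evaluated at $Y'$, is a positive multiple of the sum of the $b(Y_H)$ with $\kappa(Y_H)=\kappa(Y')$. So it vanishes unless the semisimple element of the datum is conjugate to $s$, that is, unless the datum is $H_{E'}$ for a quadratic field $E'$. For $H$ it is non-negative, and positive on $\mathcal C$. By \ref{types}, we can take $f_\ell^H$ stabilizing, with non-negative traces and with positive trace on $\Pi'_\ell$.

\emph{Auxiliary primes.} Choose a non-empty finite set $\mathcal W$ of primes outside $S$, split in $E$, such that every other quadratic field unramified outside $S\cup\{q\}$ is inert at one of them. At $w\in\mathcal W$ let $f_w$ be a Casselman function with $T_0$ maximal. Its transfer to $H_{E'}$ vanishes unless $w$ splits in $E'$. Spherical functions have zero transfer to ramified data. So only $H$ contributes.

\emph{The other primes of $S$.} Let $f_p$ be the characteristic function of a small compact open subgroup. Here, and at $\mathcal W$, the group $H$ is a Levi subgroup, and the trace of $f_p^H$ on a representation is the trace of $f_p$ on the induced one.

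\emph{The prime $q$.} Let $T$ be a minimal Levi subgroup of $H$, let $A$ be its split part, of rank $4$, and let $M=Z_{G_7}(A)$. Then $M$ has type $A_1^3$, and $T$ is an endoscopic group of $M$. The abelian Weyl group of $M$ acts rationally on $\mathfrak t=\operatorname{Lie}T$. The characteristic function of an invariant lattice in $\mathfrak t$ is therefore the pullback of a test function $\beta$ on the adjoint quotient of $\operatorname{Lie}M$. The conjugates of a Kostant section form an open set which maps submersively onto this quotient. So there is a function $\varphi$ supported on this set with stable orbital integrals $\beta$, and by \cite{Ko} it transfers to the characteristic function of the lattice. By \ref{types} (a), for large $m$ the function $\varphi_m$ on $M$ transfers to $1_{T_0}$, with $T_0$ an arbitrarily small compact open subgroup.

Let $a\in A(\Q_q)$ be strictly dominant. Let $f_q$ be supported on the conjugates of $a^j\operatorname{supp}\varphi_m$, with orbital integral at $a^jx$ equal to that of $\varphi_m$ at $x$. An element of $H$ matching $a^jx$ centralizes a split torus of rank $4$, so it is conjugate into $T$. By \eqref{branch}, the roots of $A$ in $G_7$ form a system of type $F_4$, all of whose automorphisms come from $H(\Q_q)$. So after conjugation the two elements match in $M$. By descent of transfer factors to Levi subgroups \cite[I.3]{MW}, $f_q^H$ is a Casselman function. By Lemma~\ref{twisted} (d), $\Pi'_q$ has an exponent trivial on $T_0$ when $m$ is large.

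\emph{The real place.} As $k$ is large, the parameter of $\Pi'_\infty$ gives a discrete parameter $\phi$ for $G_7(\R)$ with regular highest weight. Let $f_\infty$ be a pseudo-coefficient of the generic member of its packet, and normalize transfer factors by the same Whittaker datum. By Shelstad's identities \cite[Thm~11.5]{She}, $f_\infty^H$ is cuspidal, and has stable trace $1$ on every parameter lying over $\phi$ and $0$ on the other discrete parameters.

\emph{The centre.} Average each $f_v$ over $\mu_2(\Q_v)$. This multiplies the trace of $f_v^H$ on a representation by $1$ or $0$, according to whether its central character restricts to $\lambda_v$ or not. For $\Pi'$ the factor is $1$.

By \ref{TF} (a) and (b), $\Tr f$ is proportional to the trace of $f^H$ on $H_c$. By \ref{TF} (d), $G_7$ has a discrete automorphic representation with the desired Satake parameters. It has trivial central character, is in the discrete series at $\infty$, and contains one of finitely many types at $\ell$. Lemma~\ref{inner} moves it to the simply connected cover $\tilde G$ of $G_7^c$. Let $\Sigma$ consist of $S$, $q$, $\mathcal W$ and the auxiliary prime of that lemma.

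Finally, the map
$$\tilde G(\Q)\backslash\tilde G(\A)/\mu_2(\A)\tilde K^\Sigma\to G_7^c(\Q)\backslash G_7^c(\A)/K^\Sigma$$
of compact spaces is injective, because a positive rational number all of whose valuations are even is a square. Restriction of functions is therefore surjective. It commutes with the Hecke operators of $\tilde G$, and eigenforms span a dense subspace. So some eigenform on $G_7^c$ restricts to a function which is not orthogonal to ours, and it has the required Satake parameters.
\end{proof}

\section{Galois representations}
In this last section we first treat $G_7^c$, and then prove Theorem~\ref{main}.

\begin{prop}\label{e7}
Let $\Pi$ be an automorphic representation of $G_7^c$, unramified outside a finite set $\Sigma\supset S_0\cup\{\ell\}$. Then there is a continuous representation $\Gm_\Sigma\to\GL_{133}(\Qlb)$ with $\Frob_p\sim\Ad c_p(\Pi)$ for all $p\notin\Sigma$.
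\end{prop}
\begin{proof}
Fix a prime $w\notin\Sigma$. It suffices to prove the assertion for $\Sigma'=\Sigma\cup\{w\}$, since two choices of $w$ give the same semisimple representation. Let $\T$ be the Hecke algebra of a level $K^\ell$ for $\Pi$.

{\bf Step 1.} The set $\Omega$ lies on a sphere. So we can choose a regular highest weight $\xi$ such that the $56$ numbers $\langle\omega,\xi+\rho\rangle$ are distinct and no three are in arithmetic progression. Fix a type, and let $\pi$ have highest weight $\xi$, level $K^\ell$, and contain the $n$-th character of the type for some large $n$.

By Lemma~\ref{inner}, the Hecke eigenvalues of $\pi$ occur on the group of Section~4 with every discrete series representation of weight $\xi$. The resulting representations are cuspidal, being tempered at $\infty$. Let $U$ be the semisimplification of their generalized eigenspace in $H^{27}_c(\Sh_{K,\bar\Q},V_\xi)$, for a small level $K$. By \cite[\S6]{LLZ}, the Hodge--Tate decomposition of this cohomology is given by $56$ coherent cohomology groups, of weights $27/2+\langle\omega,\xi+\rho\rangle$. Cusp forms inject into coherent cohomology \cite[Thm~2.7]{Ha}, and each of the $56$ groups receives one of the discrete series. So the Hodge--Tate weights of $U$ are exactly these $56$ numbers. By Proposition~\ref{ES}, for $p\notin\Sigma'$ the eigenvalues of $\Frob_p$ on $U$ are among the $p^{27/2}\omega(c_p(\pi))$.

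{\bf Step 2.} Let $H$ be the monodromy group of $U$. Its elements have at most $56$ distinct eigenvalues. By Sen's theorem a maximal torus $T_H$ contains a conjugate of the Hodge--Tate cocharacter. So $T_H$ has exactly $56$ distinct weights on $U$, no three in arithmetic progression. Hence every constituent of $U|_{H^\circ}$ is minuscule, and two of them are isomorphic or have no weight in common.

The group $H/H^\circ$ permutes the $56$ weights, through its action on the based root datum. If a component acts non-trivially, each of its elements has two eigenvalues whose ratio is a non-trivial root of unity of order at most $56$. The field cut out by this action is unramified outside $\Sigma'$ and has degree at most $56!$. By Hermite's theorem there is a finite set $\mathcal P$ of primes outside $\Sigma'$, independent of $\pi$, whose Frobenius elements meet every conjugacy class in the Galois groups of all such fields. Let $\cX$ be the set of those $\pi$ for which no such ratio occurs among the $\omega(c_p(\pi))$, $p\in\mathcal P$. By Lemmas~\ref{dense} and \ref{generic}, $\cX$ is separating.

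For $\pi\in\cX$ the action is trivial, so every component of $H$ contains an element $z$ of finite order centralizing $H^\circ$. For general $t\in T_H$ the element $zt$ has at most $56$ eigenvalues, so $z$ is a scalar on each weight space. Therefore the sum $U_0$ of the distinct constituents of $U$ has dimension $56$, and a general element of each component has $56$ distinct eigenvalues on it. For a set of primes $p$ of density one, the eigenvalues of $\Frob_p$ on $U_0$ are thus exactly the $p^{27/2}\omega(c_p(\pi))$.

{\bf Step 3.} Let $\Delta=\{(\gamma,u)\in\Gm_{\Sigma'}\times\cO^\times:u^2=\cyc(\gamma)\}$, and let $\rho_\pi=U_0\otimes u^{27}$. To $\gamma=(\Frob_p,\pm p^{-1/2})$ attach the class $c_\gamma=\pm c_p$, where $-1$ is the non-trivial central element of the dual group. Let $r$ be the representation of dimension $56$. Then $\rho_\pi(\gamma)\sim r(c_\gamma(\pi))$ over a set of primes of density one. Lemma~\ref{interp} gives a map $Q\colon\Delta\to\T[X]$.

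Now let $\gamma$ lie over any prime $p\notin\Sigma'$. By continuity $\rho_\pi(\gamma)\sim r(t)$ for some $t\in T$, and by Step 1 its eigenvalues are among those of $r(c_\gamma(\pi))$. By Lemma~\ref{class}, $Q(\gamma)$ agrees with the characteristic polynomial of $r(c_\gamma)$ at all $\pi\in\cX$ for which $c_p(\pi)$ avoids a fixed hypersurface. By Lemma~\ref{generic} the two polynomials are equal in $\T[X]$.

Apply \ref{genpt} to the point defined by $\Pi$, and then Proposition~\ref{crit} and Lemma~\ref{spec}. We get a continuous homomorphism from $\Delta$ to the dual group with $\gamma\sim c_\gamma(\Pi)$. The element $(1,-1)$ maps to $-1$, so the adjoint representation descends to $\Gm_{\Sigma'}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\T$ be the Hecke algebra of $G_4$ at a level $K^\ell$ for $\pi$. Let $x$ be the point defined by $\pi$, and let $R$, $K$ and $c_p\in T(K)$ be as in \ref{genpt}.

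{\bf Step 1.} Let $E$ be admissible. Propositions~\ref{transfer} and \ref{e7} attach representations of dimension $133$ to a set of automorphic representations of $G_4\times U(1)$, which is separating by Lemma~\ref{dense}. By Lemma~\ref{interp} such representations exist for all automorphic representations of the same level outside $\ell$, in particular for those with $\chi=1$. Apply Lemma~\ref{interp} again, now to $\T$, and use two disjoint choices of auxiliary primes. We obtain a continuous semisimple representation $A_E$ of $\Gm_{S\cup\{q\}}$ over $K$ with
\begin{equation}\label{AE}
A_E(\Frob_p)\sim r_{52}(c_p)\oplus\big(r_{27}(c_p)\otimes(\eta\oplus\Ind\psi)(\Frob_p)\big)
\end{equation}
for all $p\notin S\cup\{q\}$. Here $\psi$ is the $\ell$-adic character of the absolute Galois group $\Gm_E$ attached to $\chi_{0,E}$. Its values at split primes are algebraic numbers and are not roots of unity.

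{\bf Step 2.} We claim that $\Gm_E$ has a continuous semisimple representation $B_E$, with connected monodromy group, which is unramified with Frobenius $\sim r_{27}(c_p)$ above every split prime $p\notin S$.

The $c_p$ are generic, and $\psi$ takes infinitely many values on each non-empty open set. So Lemma~\ref{conn} applies to $A_E|_{\Gm_E}\times\psi$ and the torus $T\times\G_m$. The monodromy group is connected with maximal torus $T\times\G_m$, and $\psi$ is the second projection. The Weyl group fixes this character. It also preserves the sum of the squares of the weights of $A_E$, and for this quadratic form $T$ and $\G_m$ are orthogonal. Hence $\G_m$ is central. Let $B_E$ be the part of $A_E$ on which $\G_m$ has weight one, twisted by $\psi^{-1}$.

A Frobenius element above $p$ has semisimple part conjugate to some $(t,z)$, where $z$ is its image under $\psi$. It has the same eigenvalues on $A_E$ as $(c_p,z)$, so $t$ is generic. Group these eigenvalues into classes modulo $\bar\Q^\times$. The classes with four elements are the $\alpha(t)\cdot\{1,1,z,z^{-1}\}$ with $\alpha$ a short root, and likewise for $c_p$. As $z\neq\pm1$, comparing the repeated elements gives $r_{27}(t)\sim r_{27}(c_p)$. This proves the claim.

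{\bf Step 3.} Next we descend to $\Q$. By the Chebotarev theorem, $B_E$ is isomorphic to its conjugate, and $B_E$ and $B_{E'}$ agree on $\Gm_{EE'}$. By connectedness, the distinct constituents of $B_E$ remain irreducible and distinct on every open subgroup.

Fix admissible fields $E\ne E'$. Let $Y$ be a constituent of $B_E$, and let $Y'$ be the constituent of $B_{E'}$ with the same restriction to $\Gm_{EE'}$. The conjugate of $Y$ is a constituent of $B_E$ with this restriction too, so it is isomorphic to $Y$. Thus $Y$ has two extensions to $\Gm_\Q$, and exactly one of them restricts to $Y'$. Summing these extensions with the right multiplicities, we get a continuous representation $B$ of $\Gm_\Q$ which extends $B_E$ and $B_{E'}$. Its monodromy group $H$ is connected, because $\Gm_E$ and $\Gm_{E'}$ generate $\Gm_\Q$.

Let $E''$ be a third admissible field. Corresponding constituents of $B|_{\Gm_{E''}}$ and $B_{E''}$ differ by a twist which is trivial on $\Gm_{EE''}$, and also by one which is trivial on $\Gm_{E'E''}$. By connectedness these twists coincide, so they are trivial. Hence $B$ extends $B_{E''}$. Every $p\notin S$ splits in some $E''$. So $B$ factors through $\Gm_S$, and $B(\Frob_p)\sim r_{27}(c_p)$ for all $p\notin S$.

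{\bf Step 4.} By Lemma~\ref{conn} we may assume that $T$, embedded by $r_{27}$, is a maximal torus of $H$. The Weyl group of $H$ lies in $W$. So the character of $r_{52}|_T$ is the character of a virtual representation $Y^+-Y^-$ of $H$, where $Y^+$ and $Y^-$ have no common constituent. By Lemma~\ref{class} its value at $B(\Frob_p)$ is $\Tr r_{52}(c_p)$. Therefore \eqref{AE} gives an isomorphism of Galois representations
$$A_E\oplus Y^-\cong Y^+\oplus\big(B\otimes(\eta\oplus\Ind\psi)\big).$$
If $Y^-\ne0$, then $Y^-$ has a constituent in common with the last summand. So $\eta$ or $\Ind\psi$ occurs in $B^*\otimes Y^-$, and comes from a representation of $H$. Both have determinant $\eta$, which contradicts the connectedness of $H$. Hence $Y^-=0$.

By Lemma~\ref{embed}, the identity of $T$ extends to an embedding $H\to F_4$. We obtain $\rho\colon\Gm_S\to F_4(K)$ with $r_{27}\circ\rho\cong B$ and $\rho(\Frob_p)\sim c_p$ for all $p\notin S$. By \ref{cont} (c), the trace of $B$ is a continuous $R$-valued function. Lemma~\ref{spec} now specializes $\rho$ at $x$ to the required homomorphism $\rho_\pi$.
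\end{proof}

\begin{thebibliography}{BHKT}
\bibitem[Ar]{Ar} Arthur, J.: The invariant trace formula II. \textit{J. Amer. Math. Soc.} \textbf{1} (1988).
\bibitem[BST]{BST} Bakker, B.; Shankar, A.; Tsimerman, J.: Integral canonical models of exceptional Shimura varieties. arXiv:2405.12392.
\bibitem[BLLS]{BLLS} Bergeron, N.; Linnell, P.; L\"uck, W.; Sauer, R.: On the growth of Betti numbers in $p$-adic analytic towers. \textit{Groups Geom. Dyn.} \textbf{8} (2014).
\bibitem[BHKT]{BHKT} B\"ockle, G.; Harris, M.; Khare, C.; Thorne, J.: $\hat G$-local systems on smooth projective curves are potentially automorphic. \textit{Acta Math.} \textbf{223} (2019).
\bibitem[BG]{BG} Buzzard, K.; Gee, T.: The conjectural connections between automorphic representations and Galois representations. arXiv:1009.0785.
\bibitem[Ca]{Ca} Casselman, W.: Characters and Jacquet modules. \textit{Math. Ann.} \textbf{230} (1977).
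\bibitem[EP]{EP} Emerton, M.; Pa\v sk\=unas, V.: On the density of supercuspidal points of fixed regular weight in local deformation rings and global Hecke algebras. arXiv:1809.06598.
\bibitem[FC]{FC} Faltings, G.; Chai, C.-L.: Degeneration of abelian varieties. Springer, 1990.
\bibitem[FaS]{FaS} Fargues, L.; Scholze, P.: Geometrization of the local Langlands correspondence. arXiv:2102.13459.
\bibitem[FS]{FS} Fintzen, J.; Shin, S. W.: Congruences of algebraic automorphic forms and supercuspidal representations. arXiv:2009.08476.
\bibitem[GK]{GK} Goldring, W.; Koskivirta, J.-S.: Strata Hasse invariants, Hecke algebras and Galois representations. \textit{Invent. Math.} \textbf{217} (2019).
\bibitem[Gr]{Gr} Gross, B.: Algebraic modular forms. \textit{Israel J. Math.} \textbf{113} (1999).
\bibitem[GS]{GS} Gross, B.; Savin, G.: Motives with Galois group of type $G_2$. \textit{Compositio Math.} \textbf{114} (1998).
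\bibitem[Ha]{Ha} Harris, M.: Automorphic forms of $\bar\partial$-cohomology type as coherent cohomology classes. \textit{J. Differential Geom.} \textbf{32} (1990).
\bibitem[HLTT]{HLTT} Harris, M.; Lan, K.-W.; Taylor, R.; Thorne, J.: On the rigid cohomology of certain Shimura varieties. \textit{Res. Math. Sci.} \textbf{3} (2016).
\bibitem[He]{He} He, X.: Hecke algebras and $p$-adic groups. \textit{Current Developments in Mathematics 2015}.
\bibitem[HL]{HL} Henniart, G.; Lemaire, B.: Repr\'esentations des espaces tordus sur un groupe r\'eductif connexe $p$-adique. \textit{Ast\'erisque} \textbf{386} (2017).
\bibitem[Ja]{Ja} Jantzen, J. C.: Darstellungen halbeinfacher algebraischer Gruppen und zugeordnete kontravariante Formen. \textit{Bonner Math. Schriften} \textbf{67} (1973).
\bibitem[KLV]{KLV} Kazhdan, D.; Larsen, M.; Varshavsky, Y.: The Tannakian formalism and the Langlands conjectures. \textit{Algebra Number Theory} \textbf{8} (2014).
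\bibitem[Ko]{Ko} Kottwitz, R.: Transfer factors for Lie algebras. \textit{Represent. Theory} \textbf{3} (1999).
\bibitem[KS]{KS} Kottwitz, R.; Shelstad, D.: Foundations of twisted endoscopy. \textit{Ast\'erisque} \textbf{255} (1999).
\bibitem[KrS]{KrS} Kret, A.; Shin, S. W.: Galois representations for general symplectic groups. \textit{J. Eur. Math. Soc.} \textbf{25} (2023).
\bibitem[Lab]{Lab} Labesse, J.-P.: Cohomologie, stabilisation et changement de base. \textit{Ast\'erisque} \textbf{257} (1999).
\bibitem[La]{La} Lafforgue, V.: Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale. \textit{J. Amer. Math. Soc.} \textbf{31} (2018).
\bibitem[LLZ]{LLZ} Lan, K.-W.; Liu, R.; Zhu, X.: De Rham comparison and Poincar\'e duality for rigid varieties. arXiv:1912.13030.
\bibitem[LP]{LP} Larsen, M.; Pink, R.: On $\ell$-independence of algebraic monodromy groups in compatible systems of representations. \textit{Invent. Math.} \textbf{107} (1992).
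\bibitem[LMW]{LMW} Lemaire, B.; M\oe glin, C.; Waldspurger, J.-L.: Le lemme fondamental pour l'endoscopie tordue: r\'eduction aux \'el\'ements unit\'es. arXiv:1506.03383.
\bibitem[MY]{MY} Madapusi, K.; Youcis, A.: On canonicity for integral models of Shimura varieties with hyperspecial level. arXiv:2604.06442.
\bibitem[MW]{MW} M\oe glin, C.; Waldspurger, J.-L.: Stabilisation de la formule des traces tordue. Birkh\"auser, 2016.
\bibitem[Ng]{Ng} Ng\^o, B. C.: Le lemme fondamental pour les alg\`ebres de Lie. \textit{Publ. Math. IH\'ES} \textbf{111} (2010).
\bibitem[SR]{SR} Salamanca-Riba, S.: On the unitary dual of real reductive Lie groups and the $A_{\mathfrak q}(\lambda)$ modules: the strongly regular case. \textit{Duke Math. J.} \textbf{96} (1999).
\bibitem[Sh]{Sh} Shan, Y.: Level one automorphic representations of an anisotropic exceptional group over $\Q$ of type $F_4$, arXiv:2407.05859; The global exceptional theta correspondence for the dual pair $F_4\times\PGL_2$, arXiv:2501.19101.
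\bibitem[She]{She} Shelstad, D.: Tempered endoscopy for real groups III. \textit{Represent. Theory} \textbf{12} (2008).
\bibitem[Ta]{Ta} Taylor, R.: Galois representations associated to Siegel modular forms of low weight. \textit{Duke Math. J.} \textbf{63} (1991).
\bibitem[Vi]{Vi} Vinberg, E.: On invariants of a set of matrices. \textit{J. Lie Theory} \textbf{6} (1996).
\bibitem[W1]{W1} Waldspurger, J.-L.: Le lemme fondamental implique le transfert. \textit{Compositio Math.} \textbf{105} (1997).
\bibitem[W2]{W2} Waldspurger, J.-L.: L'endoscopie tordue n'est pas si tordue. \textit{Mem. Amer. Math. Soc.} \textbf{194} (2008).
\bibitem[We]{We} Wedhorn, T.: Congruence relations on some Shimura varieties. \textit{J. Reine Angew. Math.} \textbf{524} (2000).
\bibitem[Zh]{Zh} Zhu, X.: Affine Grassmannians and the geometric Satake in mixed characteristic. \textit{Ann. of Math.} \textbf{185} (2017).
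\end{thebibliography}
\end{document}
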